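\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bp}{\mathbf p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\house}{house}

\begin{document}
\title[The relative Schinzel--Zassenhaus problem]{The relative
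Schinzel--Zassenhaus problem over abelian extensions and torsion fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha$ be a nonzero algebraic integer, not a root of unity, of degree $D$
over an infinite Galois extension $L$ of a number field $K$. We give a criterion
on $\Gal(L/K)$ under which some conjugate of $\alpha$ has modulus at least
$1+c/D$, where $c>0$ does not depend on $\alpha$. This solves the relative
Schinzel--Zassenhaus problem over the maximal abelian extension of every number
field $K$, with $c$ depending only on $[K:\Q]$. Dimitrov had solved the case
$K=\Q$; for general $K$, the bounds of Amoroso--Zannier and Amoroso--Delsinne lose
a power of $\log D$. The criterion also applies to the field generated by the
torsion points of an elliptic curve over $\Q$, where it extends Habegger's height
gap to all relative degrees. The proof combines Dimitrov's use of P\'olya's
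inequality with a twisted norm that produces congruences at all places above a
prime at once.
\end{abstract}

\maketitle

\section{A criterion for the relative Schinzel--Zassenhaus bound}

We work in a fixed algebraic closure $\Qbar$ of $\Q$. We write $\mu_\infty$ for
the group of roots of unity, $h$ for the absolute logarithmic Weil height, and
$\house(\alpha)$ for the largest modulus of a conjugate of $\alpha$ over $\Q$.
The conjecture of Schinzel and Zassenhaus \cite{SZ} was proved by Dimitrov
\cite[Theorem~1]{Dim}:

\begin{theorem}\label{thm:Dim}
A nonzero algebraic integer $\alpha\notin\mu_\infty$ of degree $n$ satisfies
$\house(\alpha)\ge 2^{1/(4n)}$.
\end{theorem}

Let $K^{\ab}$ be the maximal abelian extension of a number field $K$. The relative
Lehmer conjecture (see \cite{AZ00,Car}) predicts that $h(\alpha)\ge c(K)/D$ for
$\alpha\in\Qbar^*\setminus\mu_\infty$, where $D$ is the degree of $\alpha$ over
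$K^{\ab}$. For algebraic integers it would give $\house(\alpha)\ge1+c(K)/D$. The
\emph{relative Schinzel--Zassenhaus problem} asks for this last inequality, and it
can be posed over any algebraic extension $L$ of $\Q$.

We prove a form of it that applies to all algebraic numbers. If
$\alpha_1,\dots,\alpha_D$ are the conjugates of $\alpha$ over $L$, put
$$h_L(\alpha)=h(1:\alpha_1:\dots:\alpha_D).$$
Then $h(\alpha)\le h_L(\alpha)\le Dh(\alpha)$, and
$h_L(\alpha)\le\log\house(\alpha)$ when $\alpha$ is a nonzero algebraic integer.
We say that $L$ has \emph{property} (SZ) with constant $c>0$ if
\begin{equation}\label{eq:SZ}
h_L(\alpha)\ge\frac{c}{[L(\alpha):L]}\qquad
\text{for every }\alpha\in\Qbar^*\setminus\mu_\infty .
\end{equation}
This property passes to subfields of $L$. It implies $h(\alpha)\ge c/D^2$ and, for
algebraic integers, $\house(\alpha)\ge1+c/D$. Here is our criterion.

\begin{theorem}\label{thm:main}
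Let $K$ be a number field, let $p$ be a prime, and let $L$ be a Galois extension of
$K$ that contains $\mu_{p^\infty}$. Put $G=\Gal(L/K)$. For a place $v$ of $L$, let
$D_v$ and $I_v$ be its decomposition and inertia groups. Suppose that $G$ has a
closed normal subgroup $N_1$ which is a $p$-adic Lie group, and that for every
$v\mid p$:
\begin{itemize}
\item[(a)] $N_1\cap I_v$ is open in $I_v$;
\item[(b)] the centre of $G$ contains an element of $D_v$ that acts on the residue
field as $x\mapsto x^{p^f}$ for some $f\ge1$;
\item[(c)] the centre of $G$ contains an element of $I_v$ whose action on
$\mu_{p^\infty}$ has infinite order.
\end{itemize}
Then $L$ has property \textup{(SZ)}.
\end{theorem}

For abelian extensions the constant can be made uniform:

\begin{theorem}\label{thm:ab}
For every $k\ge1$ there is $c(k)>0$ such that $K^{\ab}$ has property \textup{(SZ)}
with constant $c(k)$ for every number field $K$ of degree $k$. In particular, every
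nonzero algebraic integer $\alpha\notin\mu_\infty$ satisfies
$$\house(\alpha)\ge 1+\frac{c(k)}{[K^{\ab}(\alpha):K^{\ab}]}.$$
\end{theorem}

\begin{remark}
The order $1/D$ is optimal. For $\alpha=2^{1/n}$ we have
$h_L(\alpha)=\log\house(\alpha)=(\log2)/n$ and $D\le n$, while \eqref{eq:SZ} forces
$D\to\infty$ as $n\to\infty$.
\end{remark}

\begin{remark}
Condition (c) cannot be dropped. For odd $p$, the field
$\Q(\mu_{p^\infty},p^{1/p^\infty})$ is a $p$-adic Lie extension of $\Q$ that is
totally ramified at $p$. It satisfies (a) and (b), but it contains all the numbers
$p^{1/p^n}$.
\end{remark}

\begin{remark}
The group $G$ may be far from abelian. In Section~\ref{sec:app} we prove (SZ) for
$\Q(E_{\tors})$, where $E$ is any elliptic curve over $\Q$. We do not prove the
relative Lehmer conjecture.
\end{remark}

Amoroso and Dvornicich \cite{AD} found a height gap in $\Q^{\ab}$. Over $K^{\ab}$,
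Amoroso and Zannier \cite{AZ00} proved
$$h(\alpha)\ge\frac{c(K)}{D}\left(\frac{\log\log5D}{\log2D}\right)^{13}.$$
Amoroso and Delsinne \cite{ADe} improved the last factor to
$(\log\log5D)^3/(\log2D)^4$, and for $D=1$ a bound depending only on $[K:\Q]$ is
given in \cite{AZ10}. The closest result to ours is \cite[Theorem~2]{Dim}, where
Dimitrov proves a bound of the type \eqref{eq:SZ} over the compositum of $\Q^{\ab}$
with the field of totally $p$-adic numbers. A dynamical analogue over $\Q^{\ab}$ is
due to Cangini \cite{Can}. To our knowledge, the logarithmic factors had not been
removed from the bound for the house over $K^{\ab}$ for general $K$.

We now describe the method. Dimitrov finds a rational function $\Phi$, built from
powers of the conjugates of $\alpha$, that is congruent to a $p$-th power modulo
$p^2$. Then $\Phi^{1/p}$ has integral coefficients. If $\alpha$ is too small,
P\'olya's inequality and a theorem of Dubinin make the Hankel determinants of
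$\Phi^{1/p}$ vanish, so that $\Phi$ is a $p$-th power, and this is impossible. The
congruence comes from the dichotomy of \cite{AD}: one uses a Frobenius element in the
unramified case and an inertia element in the ramified case.

Two difficulties appear over larger fields. The first is that the congruence is
needed at \emph{every} place above $p$. The gain at the archimedean places is only
of order $1/D$, and a fixed proportion of bad places would cost a constant. Over
$\Q^{\ab}$ one automorphism serves all places, but in general the right inertia
element depends on the place. The second is that an inertia element may multiply
$\alpha$ by a root of unity, which makes the congruence useless. Over $\Q^{\ab}$ one
can then twist $\alpha$ into a smaller field, but in general no such twist exists.

We deal with both by a norm. We enlarge the stabilizer of the minimal polynomial of
$\alpha$ to a group that contains the $p$-th roots of all its elements, and we show
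that the index stays bounded. The enlargement takes place in a semidirect product
with $\mu_{p^\infty}$, which takes care of the roots of unity. We then multiply
together the polynomials in the resulting orbit. The product has simple roots.
However, at each place above $p$ its highly ramified factors fall into congruence
classes whose sizes are divisible by $p$. The remaining factors are treated with a
Frobenius element.

Central elements as in (b) and (c) were used for height gaps by Habegger \cite{Hab}
and by Amoroso, David, and Zannier \cite{ADZ}. The use of Sen's theorem to obtain
congruences in $p$-adic Lie extensions is due to Conti and Terracini \cite{CT}.

Section~\ref{sec:prelim} collects what we need on Hankel determinants, congruences,
uniform groups, and ramification. Section~\ref{sec:proof} contains the proofs of
Theorems~\ref{thm:main} and~\ref{thm:ab}, and Section~\ref{sec:app} gives two more
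applications.

\section{Preliminary results}\label{sec:prelim}

In this section and the next, $L/K$ is a Galois extension of a number field $K$,
with group $G$, and $L$ contains $\mu:=\mu_{p^\infty}$. Let
$\kappa:G\to\Z_p^*$ be the cyclotomic character. Put $\bp=p$ if $p$ is odd and
$\bp=4$ if $p=2$. Absolute values extend the standard ones on $\Q$.

\subsection{Divisors and Hankel determinants}
A \emph{divisor} is a finite sum $Z=\sum m_\beta[\beta]$, with $\beta\in\Qbar^*$ and
$m_\beta\in\Z$, that is invariant under $\Gal(\Qbar/L)$. We identify a finite
invariant set with the sum of its points. The group $G$ acts on divisors, and so does
$\mu$ by $\zeta[\beta]=[\zeta\beta]$. The operator $F[\beta]=[\beta^p]$ commutes with
$G$. Put
$$\Phi_Z(x)=\prod_\beta(1-\beta x)^{m_\beta}\in1+xL[[x]],$$
and let $\Phi_Z^{1/p}$ be its $p$-th root with constant term $1$.

For a place $v$ of $L$, let $r_v(Z)$ be the maximum of $1$ and of the $|\beta|_v$
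with $m_\beta\ne0$. It does not depend on how $v$ is extended to $\Qbar$. If a finite
invariant set $X$ is defined over a number field $M\subset L$, put
$$h(X)=\sum_{v\text{ place of }M}\frac{[M_v:\Q_v]}{[M:\Q]}\log r_v(X).$$
This height is subadditive under unions and invariant under $G$ and $\mu$. It equals
$h_L(\alpha)$ when $X$ is the set of conjugates of $\alpha$ over $L$. For a finite
place $v$ and $R\ge1$, put
$$\Bigl\Vert\sum a_nx^n\Bigr\Vert_{v,R}=\sup_n|a_n|_vR^{-n}.$$
This norm is submultiplicative, and $\Vert\Phi_Z^{\pm1}\Vert_{v,R}\le1$ whenever
$r_v(Z)\le R$.

For a series $\sum a_nx^n$, let $\cH_n=\det(a_{i+j})_{0\le i,j\le n}$. We use three
classical facts.
\begin{itemize}
\item (Kronecker) If $\cH_n=0$ for all large $n$, the series is rational.
\item (P\'olya) If $\sum a_ny^{-n}$ continues analytically to the complement of a
compact set $\mathcal K\subset\mathbb C$, and this complement is connected, then
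$\limsup|\cH_n|^{1/n^2}$ is at most the capacity of $\mathcal K$.
\item (Dubinin) A union of $t$ segments $[0,\beta]$ with $|\beta|\le R$ has capacity
at most $4^{-1/t}R$.
\end{itemize}
See \cite[Chapter~5]{Ami} or \cite[Section~2]{BGNS} for the first two, and \cite{Dub}
or \cite[Section~3]{Dim} for the third. The next lemma is Dimitrov's argument in the
form that we need.

\begin{lemma}\label{lem:hankel}
Let $Z$ be a divisor supported on at most $t$ points, with some multiplicity not
divisible by $p$. Let $X$ be a finite invariant set, let $A\ge1$, and put
$R_v=r_v(X)^A$. Suppose that $r_v(Z)\le R_v$ for all $v$ and that
$\Vert\Phi_Z^{1/p}\Vert_{v,R_v}\le1$ for all $v\mid p$. Then $Ah(X)\ge(\log4)/t$.
\end{lemma}

\begin{proof}
Let $M\subset L$ be a number field over which $Z$ and $X$ are defined, and write
$\Phi_Z^{1/p}=\sum a_nx^n\in M[[x]]$. The numbers $\binom{m/p}{n}$ lie in $\Z[1/p]$,
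so $|a_n|_v\le R_v^n$ also holds at the finite places $v\nmid p$. Hence
$|\cH_n|_v\le R_v^{n(n+1)}$ at all finite places.

At an archimedean place, each factor $(1-\beta/y)^{m_\beta/p}$ is analytic outside
$[0,\beta]$. The theorems of P\'olya and Dubinin give
$\limsup|\cH_n|_v^{1/n^2}\le4^{-1/t}R_v$.

The function $\Phi_Z$ is not the $p$-th power of a rational function, so $\cH_n\ne0$
for infinitely many $n$. Apply the product formula to these determinants, divide by
$n^2$, and let $n\to\infty$. This gives $0\le Ah(X)-(\log4)/t$.
\end{proof}

\subsection{Congruences between divisors}
For $v\mid p$, $R\ge1$, and $0<\delta<1$, put
\begin{align*}
\cB_v(R,\delta)&=\{Z:\ r_v(Z)\le R,\ \Vert\Phi_Z-1\Vert_{v,R}\le\delta\},\\
\cC_v(R,\delta)&=\cB_v(R,\delta)+p\,\{Z:\ r_v(Z)\le R\}.
\end{align*}
These are groups. They increase with $R$ and $\delta$, and they are stable under
$\mu$ and $D_v$. If $r_v(Y),r_v(Y')\le R$, then $Y-Y'\in\cB_v(R,\delta)$ if and only
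if $\Vert\Phi_Y-\Phi_{Y'}\Vert_{v,R}\le\delta$.

\begin{lemma}\label{lem:amplify}
\textup{(a)} With $\delta'=\max\{\delta^p,\delta/p\}$, the operator $F$ maps
$\cB_v(R,\delta)$ into $\cB_v(R^p,\delta')$, and $\cC_v(R,\delta)$ into
$\cC_v(R^p,\delta')$.

\textup{(b)} If $Z\in\cC_v(R,p^{-2})$, then $\Vert\Phi_Z^{1/p}\Vert_{v,R}\le1$.
\end{lemma}

\begin{proof}
(a) Write $\Phi_Z=1+\varphi$ with $\Vert\varphi\Vert_{v,R}\le\delta$. Then
$$\Phi_{FZ}(x^p)=\prod_{\zeta\in\mu_p}(1+\varphi(\zeta x))
=\sum_{J\subset\mu_p}\varphi_J(x),\qquad
\varphi_J(x)=\prod_{\zeta\in J}\varphi(\zeta x).$$
The empty set contributes $1$, and $J=\mu_p$ contributes a series of norm at most
$\delta^p$. The group $\mu_p$ permutes the other subsets freely. Each orbit
contributes $\sum_\zeta\varphi_J(\zeta x)$, which is $p$ times a subseries of
$\varphi_J$ and so has norm at most $\delta/p$. This proves the assertion for
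$\cB_v$, and the one for $\cC_v$ follows.

(b) Write $Z=Z_1+pZ_2$ as in the definition, so that
$\Phi_Z^{1/p}=\Phi_{Z_1}^{1/p}\Phi_{Z_2}$. Expand $\Phi_{Z_1}^{1/p}$ by the binomial
series and use $\bigl|\binom{1/p}{n}\bigr|_v=p^n/|n!|_v\le p^{2n}$.
\end{proof}

\subsection{Roots in uniform groups}
We use the following facts from \cite[Theorems 3.8, 3.10, 4.5, and 9.10]{DDMS}. A
finitely generated pro-$p$ group $\cG$ is \emph{uniform} if it is torsion-free and
$[\cG,\cG]\subset\cG^{\bp}$. The maps $\log$ and $\exp$ give an equivalence between
uniform groups and $\Z_p$-Lie lattices $\mathfrak g$ with
$[\mathfrak g,\mathfrak g]\subset\bp\mathfrak g$. If $\cG$ has dimension $d$, its
$p^m$-th powers form a subgroup of index $p^{dm}$. Every open subgroup of $\cG$ has
an open normal uniform subgroup whose index in it is bounded in terms of $p$ and $d$.

\begin{lemma}\label{lem:roots}
Let $\cG$ be a uniform pro-$p$ group of dimension $d$ and let $\Sigma$ be an open
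subgroup. There is an open subgroup $\Sigma'$ that contains every $x\in\cG$ with
$x^p\in\Sigma$, such that $[\Sigma':\Sigma]$ is bounded in terms of $p$ and $d$ only.
\end{lemma}

\begin{proof}
Let $V$ be an open normal uniform subgroup of $\Sigma$ of bounded index $p^c$, and
let $\mathfrak v\subset\mathfrak g$ be the Lie lattices of $V$ and $\cG$. If
$x^p\in\Sigma$ then $x^{p^{c+1}}\in V$, so
$\bp^{-1}\log x\in p^{-c-3}\mathfrak v$. The lattice $\bp^{-1}\mathfrak g$ is closed
under brackets. Let $\Lambda$ be its Lie subalgebra generated by all these elements
$\bp^{-1}\log x$.

In $\Lambda/p\Lambda$, consider the span of the brackets of length at most $n$ in
the generators. These spans increase with $n$, and they are constant from the first
time that two consecutive ones agree. Since $\dim\Lambda/p\Lambda\le d$, the brackets
of length at most $d$ span $\Lambda/p\Lambda$. By Nakayama's lemma they span
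$\Lambda$. Hence $p^m\Lambda\subset\mathfrak v$ with $m=d(c+3)$.

We have $\bp\Lambda\subset\mathfrak g$ and
$[\bp\Lambda,\bp\Lambda]\subset\bp\cdot\bp\Lambda$. Thus $\Sigma'=\exp(\bp\Lambda)$
is a uniform subgroup of $\cG$. It contains all the required $x$, and in particular
it contains $\Sigma$. Its $p^m$-th powers lie in $V$, so
$[\Sigma':\Sigma]\le p^{dm}$.
\end{proof}

\subsection{Ramification}
The following lemma is a multiplicative variant of the estimates in
\cite[Section~1]{CT}.

\begin{lemma}\label{lem:sen}
Let $K_0/\Q_p$ be finite. Let $L_0/K_0$ be a Galois extension whose inertia group $I$
is a $p$-adic Lie group of dimension $\ell>0$. Let $U$ be an open normal uniform
subgroup of $I$, and let $U^{(n)}$ be the group of $p^n$-th powers in $U$. There is
$\delta\in[1/p,1)$ such that:
\begin{itemize}
\item[(a)] $|\tau\gamma/\gamma-1|\le\delta$ whenever $n\ge0$, $\tau\in U^{(n)}$, and
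$\gamma\in L_0^*$ is fixed by $U^{(n+1)}$;
\item[(b)] $|\gamma|\le\delta$ whenever $\gamma\in L_0$ is fixed by $U$ and
$|\gamma|<1$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (b) holds because the fixed field of $U$ is discretely valued.

For (a), let $K_1$ be the completion of the fixed field of $I$, and let $e$ be its
absolute ramification index. Then $L_0K_1/K_1$ is totally ramified with group $I$.
Write $I(w)$ for the ramification groups in the upper numbering, with $I(w)=I$ for
$w\le0$. Sen's theorem \cite{Sen} gives $c>0$ such that
$$I(ne+c)\subset U^{(n)}\subset I(ne-c)\qquad\text{for all }n\ge0 .$$
Fix an integer $s\ge(2c+1)/e$.

Put $Q=I/U^{(n+1)}$, the Galois group of a totally ramified extension of $K_1$. If
$\tau$ lies in the lower ramification group $Q_i$ with $i\ge1$, then every nonzero
$\gamma$ in this extension satisfies
\begin{equation}\label{eq:lower}
|\tau\gamma/\gamma-1|\le p^{-i/(e|Q|)};
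\end{equation}
see \cite[Chapter~IV, \S2]{SerLF}. For $n<s$, the image of $\tau\in U^{(n)}$ has
$p$-power order and so lies in $Q_1$. Since $|Q|\le[I:U^{(s)}]$, the bound
\eqref{eq:lower} suffices in this case.

For $n\ge s$, put $w=ne-c\ge1$. Then $\tau\in I(w)$ and $I(w-1)\subset U^{(n-s)}$.
The image of $\tau$ lies in $Q_i$, where
$$i=\int_0^w[Q:Q(t)]\,dt\ge[Q:Q(w-1)]\ge[I:U^{(n-s)}]=p^{-(s+1)\ell}|Q|.$$
Now \eqref{eq:lower} gives a bound less than $1$ that does not depend on $n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:ab}}\label{sec:proof}

Both theorems follow from one statement in which the dependence of the constant is
recorded.

\begin{definition}\label{def:structure}
Let $d,a,f,g$ be positive integers, let $\delta\in[1/p,1)$, and put $q=p^f$. A
\emph{structure of type} $(p,d,\delta,a,f,g)$ on $L/K$ consists of
\begin{itemize}
\item a uniform pro-$p$ group $N$ of dimension $d$ with a continuous homomorphism
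$N\to G$, such that $\kappa(N)\subset1+\bp\Z_p$;
\item for each place $v\mid p$ of $L$, subgroups
$N\supset U_v^{(0)}\supset U_v^{(1)}\supset\cdots$ that map into $I_v$;
\item central elements $\sigma_1,\dots,\sigma_g$ of $G$.
\end{itemize}
They must satisfy the following conditions for every $v\mid p$ and $n\ge0$.
\begin{itemize}
\item[(S1)] If $\tau\in U_v^{(n)}$ then $\tau^p\in U_v^{(n+1)}$. Every open subgroup
of $N$ contains some $U_v^{(m)}$.
\item[(S2)] If $\tau\in U_v^{(n)}$ and $\gamma\in L^*$ is fixed by $U_v^{(n+1)}$,
then $|\tau\gamma/\gamma-1|_v\le\delta$.
\item[(S3)] If $\gamma\in L$ is fixed by $U_v^{(0)}$ and $|\gamma|_v<1$, then
$|\gamma|_v\le\delta$.
\item[(S4)] $U_v^{(0)}$ contains a central element $z$ of $N$ with
$\ord_p(\kappa(z)-1)\le a$.
\item[(S5)] Some $\sigma_i$ lies in $D_v$ and acts on the residue field as
$x\mapsto x^q$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:key}
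If $L/K$ has such a structure, then $L$ has property \textup{(SZ)} with a constant
that depends only on its type.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:key}}
Let $\alpha\in\Qbar^*\setminus\mu_\infty$, let $\Delta$ be its set of conjugates over
$L$, and let $D=|\Delta|$.

Suppose that two distinct points of $\Delta$ have a ratio $\zeta\in\mu$. Since
$\zeta\in L$, the set $\Delta$ is stable under $\zeta$, and hence under $\mu_p$. Then
$\alpha^p$ has degree $D/p$ over $L$, and $h_L(\alpha^p)=ph_L(\alpha)$. Replacing
$\alpha$ by $\alpha^p$ lowers $D$ and does not change $Dh_L(\alpha)$. We may
therefore assume that
\begin{equation}\label{eq:noratio}
\text{no two distinct points of $\Delta$ have their ratio in $\mu$.}
\end{equation}
Put
$$S=\{\tau\in N:\ \tau\Delta=\zeta\Delta\text{ for some }\zeta\in\mu\},$$
an open subgroup of $N$. Replacing $\alpha$ by $\zeta\alpha^{p^b}$ with $\zeta\in\mu$
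preserves \eqref{eq:noratio}, $D$, and $S$, and it multiplies $h_L(\alpha)$ by $p^b$.

A \emph{cocycle} will be a locally constant map $\chi$ with values in $\mu$ such that
$\chi(\tau\tau')=\chi(\tau)\,\tau(\chi(\tau'))$.

\begin{lemma}\label{lem:twist}
There is $C=C(p,d,a)$ with the following property. After replacing $\alpha$ by a
suitable $\zeta\alpha^{p^b}$, with $\zeta\in\mu$ and $p^b\le C$, there are a subgroup
$H$ with $S\subset H\subset N$ and a cocycle $\chi:H\to\mu$ such that:
\begin{itemize}
\item[(i)] $[H:S]\le C$, and $H$ contains every $\tau\in N$ with $\tau^p\in S$;
\item[(ii)] $\tau\Delta=\chi(\tau)\Delta$ for $\tau\in S$;
\item[(iii)] if $H$ contains $U_v^{(0)}$ for some $v\mid p$, then $\chi=1$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $\mu\rtimes N$ acts on divisors by $(\zeta,\tau)Z=\zeta\cdot\tau Z$. Let
$\tilde S$ be the stabilizer of $\Delta$. By \eqref{eq:noratio} it meets $\mu$
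trivially, so it projects bijectively onto $S$. It contains an open subgroup of
$\{1\}\times N$. Therefore only finitely many first coordinates occur in $\tilde S$,
and $\tilde S\subset\mu_{p^\nu}\rtimes N$ for some $\nu$.

Let $\cG=\Z_p\rtimes N$, where $N$ acts through $\kappa$. Since
$\kappa(N)\subset1+\bp\Z_p$, this group is uniform of dimension $d+1$. It surjects
onto $\mu_{p^{\nu+1}}\rtimes N$. Apply Lemma~\ref{lem:roots} to the preimage of
$\tilde S$ and take the image of the resulting subgroup. We obtain a subgroup
$\tilde H$ of $\mu_{p^{\nu+1}}\rtimes N$ that contains every element whose $p$-th
power lies in $\tilde S$, with $[\tilde H:\tilde S]\le C_0(p,d)$. Let $H$ be its
projection to $N$, and write $\tilde H\cap\mu=\mu_{p^{b_0}}$. Then
$$p^{b_0}[H:S]=[\tilde H:\tilde S]\le C_0.$$

Let $\tau\in N$ with $\tau^p\in S$, say $(\eta,\tau^p)\in\tilde S$. We have
$(\zeta,\tau)^p=(\zeta^t,\tau^p)$, where
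$t=1+\kappa(\tau)+\dots+\kappa(\tau)^{p-1}$ satisfies $\ord_pt=1$. Since
$\eta\in\mu_{p^\nu}$, there is $\zeta\in\mu_{p^{\nu+1}}$ with $\zeta^t=\eta$. Then
$(\zeta,\tau)\in\tilde H$, so $\tau\in H$. This proves (i).

For $(\zeta,\tau)\in\tilde H$, put $\chi(\tau)=\zeta^{-p^{b_0}}$. This depends only
on $\tau$ and defines a cocycle on $H$. Property (ii) holds after we replace $\alpha$
by $\alpha^{p^{b_0}}$.

Suppose finally that $H$ contains some $U_v^{(0)}$, and take $z\in H$ as in (S4).
The identity $\chi(z\tau)=\chi(\tau z)$ reads
$$\chi(\tau)^{\kappa(z)-1}=\tau(\chi(z))/\chi(z).$$
As $\kappa(z)-1$ divides $p^a$ in $\Z_p$, there is $\xi\in\mu$ with
$\chi(\tau)^{p^a}=\tau\xi/\xi$ for all $\tau\in H$. After we replace $\alpha$ by
$\xi^{-1}\alpha^{p^a}$, property (ii) holds with $\chi=1$. We may take $C=p^aC_0$.
\end{proof}

We make this replacement and let $H$ act on divisors by
$$\tau*Z=\chi(\tau)^{-1}\cdot\tau Z.$$
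The stabilizer of $\Delta$ for this action is $S$. Let $\cY$ be the orbit of
$\Delta$, and define the twisted norm
$$W=\sum_{Y\in\cY}Y.$$
Each $Y\in\cY$ is a single orbit of $\Gal(\Qbar/L)$. If a point of $\tau*\Delta$ and
a point of $\tau'*\Delta$ have their ratio in $\mu$, then $\tau^{-1}\tau'\in S$.
Together with \eqref{eq:noratio}, this shows that
\begin{equation}\label{eq:reduced}
\text{for every $n\ge0$, all the multiplicities of $F^nW$ are equal to $1$.}
\end{equation}
Moreover $W$ has at most $CD$ points, and $h(W)\le Ch_L(\alpha)$.

By (ii) and \eqref{eq:noratio}, the cocycle $\chi$ is trivial on the kernel of
$N\to G$, so it factors through the image of $H$ in $G$. Hilbert's Theorem~90 gives
$u\in L^*$ with $\chi(\tau)=\tau u/u$ for $\tau\in H$. Consequently,
\begin{equation}\label{eq:coeff}
\Phi_Y=\sum_m c_mx^m\quad\Longrightarrow\quad
\Phi_{\tau*Y}=\sum_m u^m\,\tau(c_mu^{-m})\,x^m .
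\end{equation}

The divisor $W$ was defined without reference to any place. The next lemma shows
that it satisfies a congruence at all places above $p$.

\begin{lemma}\label{lem:cong}
Let $v\mid p$, and let $\sigma\in D_v$ be central in $G$ and act on the residue field
as $x\mapsto x^q$. Then $(F^f-\sigma)W\in\cC_v(r^{q+1},\delta)$, where $r=r_v(W)$.
\end{lemma}

\begin{proof}
Call $Y,Y'\in\cY$ equivalent if $Y-Y'\in\cB_v(r,\delta)$. Let $\cE$ be an
equivalence class and let $Y_0\in\cE$. Then
$$\sum_{Y\in\cE}Y\in|\cE|\,Y_0+\cB_v(r,\delta).$$
By Lemma~\ref{lem:amplify}(a), the operator $F^f-\sigma$ maps $\cB_v(r,\delta)$ into
$\cB_v(r^{q+1},\delta)$. So it is enough to show, for each class, that either $p$
divides $|\cE|$ or $(F^f-\sigma)Y_0\in\cB_v(r^{q+1},\delta)$ for some $Y_0\in\cE$.
Write $S_Y$ for the stabilizer of $Y$ in $H$.

\smallskip
\emph{Case 1: no $Y\in\cE$ has $U_v^{(0)}\subset S_Y$.} The elements of $H$ that map
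into $I_v$ preserve $\cB_v(r,\delta)$ under the action $*$, so they permute the
classes. Let $T$ be the group of those that preserve $\cE$. It is a pro-$p$ group. We
show that it has no fixed point in $\cE$, which implies that $p$ divides $|\cE|$.

Let $Y\in\cE$. By (S1) there is $n\ge0$ such that $S_Y$ contains $U_v^{(n+1)}$ but
not $U_v^{(n)}$. Choose $\tau\in U_v^{(n)}\setminus S_Y$. Then $\tau^p\in S_Y$. Since
$S_Y$ is conjugate to $S$ in $H$, Lemma~\ref{lem:twist}(i) gives $\tau\in H$.

Write $\Phi_Y=\sum c_mx^m$ and $\gamma_m=c_mu^{-m}$. By \eqref{eq:coeff}, each
$\gamma_m$ is fixed by $S_Y$, and hence by $U_v^{(n+1)}$. By (S2),
$$|u^m\tau(\gamma_m)-c_m|_v\le\delta|c_m|_v\le\delta r^m .$$
Thus $\tau*Y$ is equivalent to $Y$. It follows that $\tau\in T$, and $\tau$ moves
$Y$.

\smallskip
\emph{Case 2: some $Y_0\in\cE$ has $U_v^{(0)}\subset S_{Y_0}$.} Then $\chi=1$ by
Lemma~\ref{lem:twist}(iii), so the coefficients $c_m$ of $\Phi_{Y_0}$ are fixed by
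$U_v^{(0)}$. The same holds for $\sigma c_m$, because $\sigma$ is central.

Let $c_m'$ be the coefficients of $\Phi_{F^fY_0}$. As a polynomial in the points of
$Y_0$, the difference $c_m'-c_m^q$ is homogeneous of degree $qm$ with coefficients in
$p\Z$. Hence
$$|c_m'-c_m^q|_v\le r^{qm}/p\le\delta r^{(q+1)m}.$$
If $|c_m|_v\le1$, then $|c_m^q-\sigma c_m|_v<1$, so $|c_m^q-\sigma c_m|_v\le\delta$
by (S3). If $|c_m|_v>1$, then (S3) applied to $1/c_m$ gives
$r^{-m}\le|c_m|_v^{-1}\le\delta$, and so
$$|c_m^q-\sigma c_m|_v\le r^{qm}\le\delta r^{(q+1)m}.$$
In both cases $|c_m'-\sigma c_m|_v\le\delta r^{(q+1)m}$. This says that
$(F^f-\sigma)Y_0\in\cB_v(r^{q+1},\delta)$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:key}]
Choose $j=j(p,\delta)$ so that $j$ iterations of
$\delta\mapsto\max\{\delta^p,\delta/p\}$ give a number at most $p^{-2}$. Put
$$Z=F^j\prod_{i=1}^g(F^f-\sigma_i)\,W,\qquad A=p^j(q+1)q^{g-1}.$$
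Let $X$ be the union of the sets $\rho W$, where $\rho$ runs over the $2^g$ products
of subfamilies of $\sigma_1,\dots,\sigma_g$. Then $h(X)\le2^gCh_L(\alpha)$, the
divisor $Z$ is supported on at most $2^gCD$ points, and $r_v(Z)\le r_v(X)^A$ at every
place.

Let $v\mid p$ and choose $\sigma_i$ as in (S5). Being central, $\sigma_i$ has the
same property at all the conjugates of $v$. Apply Lemma~\ref{lem:cong} at
$\rho^{-1}v$ and then apply $\rho$. This gives
$$(F^f-\sigma_i)\rho W\in\cC_v(r_v(X)^{q+1},\delta).$$
The divisor $Z$ is a signed sum of divisors $F^{j+fn}(F^f-\sigma_i)\rho W$ with
$0\le n\le g-1$. By Lemma~\ref{lem:amplify}, we get $Z\in\cC_v(r_v(X)^A,p^{-2})$ and
then $\Vert\Phi_Z^{1/p}\Vert_{v,r_v(X)^A}\le1$.

All the points of $X$ have the same height $h(\alpha)>0$. In the expansion of $Z$,
the points of the term $F^{j+fg}W$ have height $p^{j+fg}h(\alpha)$, and the points of
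all other terms have smaller height. By \eqref{eq:reduced}, the divisor $Z$ has a
point of multiplicity $1$. Lemma~\ref{lem:hankel} now yields
$$2^gAC\,h_L(\alpha)\ge\frac{\log4}{2^gCD}.$$
The replacement in Lemma~\ref{lem:twist} multiplied $h_L(\alpha)$ by at most $C$.
Hence \eqref{eq:SZ} holds with $c=(\log4)/(4^gAC^3)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We construct a structure on $L/K$. Every open subgroup of the compact $p$-adic Lie
group $N_1$ contains an open uniform subgroup that is characteristic in $N_1$; see
\cite[Corollaries 4.3 and 8.34]{DDMS}. So we can choose an open uniform subgroup $N$
of $N_1$ that is normal in $G$ and acts trivially on $\mu_{\bp}$.

For each prime $\fp\mid p$ of $K$, choose one place $v$ of $L$ above it. By (a), the
group $N\cap I_v$ is open in $I_v$. Thus $I_v$ is a $p$-adic Lie group, and its
dimension is positive by (c). Choose an open normal uniform subgroup $U_v$ of $I_v$
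contained in $N$, and let $U_v^{(n)}$ be its group of $p^n$-th powers. Then (S1)
holds, and Lemma~\ref{lem:sen} gives (S2) and (S3). A suitable positive power of the
element in (c) lies in $U_v$ and gives (S4). At the other places above $\fp$ we use
conjugates of these groups. They lie in $N$ because $N$ is normal, and they satisfy
the same conditions with the same $\delta$ and $a$.

There are finitely many $\fp$, so we can choose $\delta$ and $a$ to serve for all of
them. Suitable powers of the elements in (b), one for each $\fp$, give (S5) with a
common $f$. Proposition~\ref{prop:key} applies.\qed

\subsection{Proof of Theorem~\ref{thm:ab}}
Take $p=3$. Up to isomorphism there are finitely many extensions $K_0/\Q_3$ of degree
at most $k$. For each of them, local class field theory identifies the inertia group
of $K_0^{\ab}/K_0$ with the unit group of $K_0$. Fix in it an open subgroup
$U(K_0)\cong\Z_3^{[K_0:\Q_3]}$ and an element of $U(K_0)$ on which $\kappa\ne1$.
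Apply Lemma~\ref{lem:sen} to each $K_0^{\ab}/K_0$. We obtain $\delta$ and $a$ that
depend only on $k$.

Now let $[K:\Q]=k$ and $L=K^{\ab}$. Let $N=\prod_{\fp\mid3}U(K_\fp)\cong\Z_3^k$,
mapped to $G$ by the restriction maps $\Gal(K_\fp^{\ab}/K_\fp)\to G$. As $N$ is a
pro-$3$ group, $\kappa(N)\subset1+3\Z_3$. For $v$ above $\fp$, let $U_v^{(n)}$ be the
group of $3^n$-th powers in the factor $U(K_\fp)$. The place $v$ is induced by an
embedding of $L$ into $K_\fp^{\ab}$, so (S1)--(S4) hold. Since $G$ is abelian, powers
of Frobenius elements at the primes $\fp\mid3$ give (S5) with $f=k!$. Repeating one
of them if necessary, we may take $g=k$.

We have a structure of type $(3,k,\delta,a,k!,k)$, and this type depends only on $k$.
Proposition~\ref{prop:key} completes the proof.\qed

\section{Applications to torsion fields and to central extensions}\label{sec:app}

Let $E$ be an elliptic curve over $\Q$. Habegger \cite{Hab} proved that the height is
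bounded below by a positive constant on $\Q(E_{\tors})^*\setminus\mu_\infty$, and
Frey \cite{Fre} extended this, with effective constants, to certain larger fields.
These results concern the case $D=1$. When $E$ has no complex multiplication, we know
of no earlier bound of order $1/D$ for the house in terms of the degree $D$ over
$\Q(E_{\tors})$.

\begin{theorem}\label{thm:ell}
Let $E$ be an elliptic curve over a number field $K$. Suppose that for some prime
$p$, the curve has good supersingular reduction at all the primes of $K$ above $p$.
This holds whenever $E$ is defined over $\Q$. Then $L=K^{\ab}(E_{\tors})$ has
property \textup{(SZ)}.

In particular, there is $c=c(E,K)>0$ such that every
$\alpha\in\Qbar^*\setminus\mu_\infty$ of degree $D$ over $L$ satisfies
$h(\alpha)\ge c/D^2$, and also $\house(\alpha)\ge1+c/D$ if $\alpha$ is an algebraic
integer.
\end{theorem}

\begin{proof}
A curve over $\Q$ has infinitely many supersingular primes by Elkies \cite{Elk}, which
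justifies the assertion about such curves. We check the hypotheses of
Theorem~\ref{thm:main}.

The group $G$ embeds in $\Gal(K^{\ab}/K)\times\prod_\ell\GL(T_\ell E)$. So an element
that acts as a scalar on every Tate module $T_\ell E$ is central. Let $N_1$ be the
closed subgroup generated by all the inertia groups above $p$. It is normal, and it
acts trivially on $T_\ell E$ for $\ell\ne p$ because the reduction is good. Its image
in $\Gal(K^{\ab}/K)$ is a quotient of the product of the unit groups of the fields
$K_\fp$ with $\fp\mid p$. Hence $N_1$ is a closed subgroup of a $p$-adic Lie group,
and (a) holds.

Let $v\mid p$. By a theorem of Serre \cite[Chapter~IV, A.2.2]{SerAb}, the images of
$I_v$ and $D_v$ in $\GL(T_pE)$ have the same Lie algebra, which is either
$\mathfrak{gl}_2$ or a nonsplit Cartan subalgebra. In particular, some $z\in I_v$
acts on $T_pE$ as a scalar $t$ of infinite order. This element is central, and
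$\kappa(z)=t^2$ by the Weil pairing. This proves (c).

Let $\phi\in D_v$ be a Frobenius element. Some positive power of the Frobenius
endomorphism of a supersingular curve is multiplication by an integer. So there is
$m\ge1$ such that $\phi^m$ acts as a scalar on $T_\ell E$ for all $\ell\ne p$. The
image of $I_v$ in $\GL(T_pE)$ has finite index in that of $D_v$. After replacing $m$
by a multiple, we may therefore assume that $\phi^m$ acts on $T_pE$ like some
$\tau\in I_v$. Then $\phi^m\tau^{-1}$ is central and satisfies (b).
\end{proof}

Amoroso, David, and Zannier \cite{ADZ} proved a height gap in a Galois extension
whenever the fixed field of the centre has finite local degree at some prime of $K$.
If this holds at all the primes above one rational prime, we obtain the relative bound
as well.

\begin{theorem}\label{thm:central}
Let $L/K$ be a Galois extension of a number field $K$, and let $L'$ be the fixed field
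of the centre of $\Gal(L/K)$. If $L'$ has finite local degree at every prime of $K$
above some rational prime $p$, then $L$ has property \textup{(SZ)}.
\end{theorem}

\begin{proof}
Adjoining $\mu_{p^\infty}$ to $L$ does not enlarge $L'$, so we may assume that
$\mu_{p^\infty}\subset L$. Let $G_0$ be the centre of $G$, and let $v\mid p$. By
assumption $D_v\cap G_0$ is open in $D_v$. It is the Galois group of an abelian
extension of a finite extension of $\Q_p$. By local class field theory, its inertia
subgroup $I_v\cap G_0$ is a $p$-adic Lie group. Being central, this subgroup depends
only on the prime of $K$ below $v$. The product of these finitely many groups is a
subgroup $N_1$ that satisfies (a).

Every element of $D_v$ has a positive power in $G_0$. Applying this to a Frobenius
element gives (b). Applying it to an element of $I_v$ on which $\kappa$ has infinite
order gives (c).
\end{proof}

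\begin{remark}
When $K=\Q$ and $L'$ is totally $p$-adic, Theorem~\ref{thm:central} includes the field
treated in \cite[Theorem~2]{Dim}, though without the explicit constants given there.
\end{remark}

\end{document}
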